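# Shear-induced chaos for the two-dimensional stochastic Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Navier–Stokes equations on the square torus, with a suitable steady force and additive, spatially homogeneous, white-in-time noise, have a positive top Lyapunov exponent for their unique stationary measure. The equations are not truncated, and the proof is not computer-assisted. The force places a shear flow at a supercritical Hopf bifurcation. We show that the exponent, divided by the noise amplitude, converges to the exponent of the Hopf normal form with additive noise. We then show that normal forms with arbitrarily strong shear occur.

## 1. Introduction

Let $H^m$ be the Sobolev space of mean-zero, divergence-free fields on $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$. Put $A=-\Delta$, $\|u\|_m=\|A^{m/2}u\|_{L^2}$ and $\|u\|=\|u\|_0$. With $\mathsf P$ the Leray projection, put
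$$B(u,v)=-\mathsf P(u\cdot\nabla v+v\cdot\nabla u).$$

Fix $\gamma>4$, and let $W$ be the Wiener process with covariance $A^{-\gamma}$. Its paths lie in $H^3$. Let $e=(0,1)$, and let $E$ be the four-dimensional space of shear flows with frequencies $\pm e,\pm3e$. Let $W'$ be an independent standard Brownian motion in $E$. For $M\ge1$ consider
$$du=\big(-Au+\tfrac12B(u,u)+f\big)dt+\varepsilon\,(dW+M\,dW').\tag{1}$$

It is classical that (1) has a unique stationary measure [KS, Ch. 3]. Let $\Phi^u(t,s)$ be the propagator of the linearised equation $\dot v=-Av+B(u,v)$. Along the stationary solution, the limit
$$\lambda_1=\lim_{t\to\infty}t^{-1}\log\|\Phi^u(t,0)\|_{H^0\to H^0}$$
exists almost surely and is deterministic.

**Theorem 1.** *There is a shear force $f_*$, with frequencies $\pm Ne,\pm2Ne$ for some $N$, with the following property. For every $\gamma>4$ there are $M,c,\varepsilon_0>0$ such that*
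$$\lambda_1\ge c\,\varepsilon>0\qquad\text{whenever }0<\varepsilon<\varepsilon_0\text{ and }\|f-f_*\|_3\le\varepsilon^2.$$

### Previous results

Doan, Engel, Lamb and Rasmussen [DELR] studied the Hopf normal form with additive noise. At the bifurcation point, in a rotating frame, it reads
$$dZ=(-a+ib)|Z|^2Z\,ds+\sigma\,d\mathsf B,\qquad a,\sigma>0,\tag{2}$$
where $\mathsf B$ is a standard planar Brownian motion. They conjectured that large shear $b$ gives a positive exponent, and they expected other systems near a Hopf bifurcation to behave similarly. Chemnitz and Engel [CE] gave the first proof of positivity for the normal form, and Baxendale [Bax] proved the conjecture. We use the following facts from [Bax, §§1–3].

> **(B)** For every initial point and every nonzero initial tangent vector, the linearisation of (2) almost surely has exponential growth rate $\sigma\sqrt a\,\lambda_H(b/a)$. The function $\lambda_H$ is even and negative near $0$, and $\lambda_H(x)\sim Cx^{2/3}$ as $x\to\infty$, with $C>0$.

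For stochastic fluids, positivity of $\lambda_1$ is known for Galerkin truncations [BPS], by the finite-dimensional method of [BBPS1]. The Lagrangian chaos of [BBPS2] concerns fluid particles rather than the velocity field.

For the full equations with power-law noise, the best results were that $\lambda_1>-\infty$ [HPRY] and that the projective process is uniquely ergodic [LLL, PSR]. Punshon-Smith and Rosati [PSR] describe positivity as "widely open for SPDEs". Amplitude equations have been used to approximate stationary measures [BH] and finite-time exponents [BB] of SPDEs. For the deterministic Navier–Stokes equations, Cadiot [Ca] gave a computer-assisted construction of a chaotic invariant set; this does not determine the exponent of typical trajectories.

To our knowledge, Theorem 1 is the first proof of a positive exponent for the untruncated, uniquely ergodic stochastic Navier–Stokes equations. Our force is specially chosen, and our noise is small and acts on every mode. We do not address the conjecture that $\lambda_1>0$ for a given forcing at all small viscosities.

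### The two results behind Theorem 1

Let $u_*=(U_*(x_2),0)$, where $U_*$ is a mean-zero trigonometric polynomial of period $2\pi/N$ with $N\ge4$. It is a steady state for the force $f_*=Au_*$. The operator $L=-A+B(u_*,\cdot)$ preserves each *fibre*, that is, each space of complex fields with frequencies in a set $k+N\mathbb Ze$. We call $u_*$ a *Hopf shear flow* if (H1) and (H2) hold.

**(H1)** On one fibre with $k_1>0$, the operator $L$ has an algebraically simple eigenvalue $i\omega$, $\omega\in\mathbb R$. Apart from this eigenvalue and its conjugate on the opposite fibre, the spectrum on every fibre lies in $\{\operatorname{Re}\lambda<0\}$.

Let $\varphi$ be the eigenvector, and let $\ell$ be the left eigenfunctional supported on the same fibre, with $\ell(\varphi)=1$. Taking inverses on the relevant fibres, put
$$\chi_2=\tfrac12(2i\omega-L)^{-1}B(\varphi,\varphi),\qquad \chi_0=-L^{-1}B(\varphi,\bar\varphi).$$

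**(H2)** The coefficient $\Gamma=\ell\big(B(\bar\varphi,\chi_2)+B(\varphi,\chi_0)\big)=-a+ib$ has $a>0$.

Since $\ell$ involves only modes with $k_1>0$, the process $\ell(W)$ is $\sigma$ times a standard planar Brownian motion, for some $\sigma>0$.

**Theorem 2.** *For every Hopf shear flow and every $\gamma>4$ there is $M_0$ such that, for each $M\ge M_0$,*
$$\lim_{\varepsilon\to0}\lambda_1/\varepsilon=\sigma\sqrt a\,\lambda_H(b/a),$$
*uniformly over $\|f-f_*\|_3\le\varepsilon^2$.*

**Theorem 3.** *The ratios $b/a$ of the Hopf shear flows with stream functions of the form $R\cos Nx_2+P\cos2Nx_2+Q\sin2Nx_2$ are dense in $\mathbb R$.*

Theorems 2 and 3 and (B) imply Theorem 1. They also show that negative exponents occur in the same family.

A finite-time approximation by (2) cannot prove Theorem 2, for two reasons. First, the stationary measure might concentrate near another attractor. Section 4 shows that the stronger noise in $E$ selects $u_*$, whatever the other attractors are. Second, rare excursions can rotate the tangent vector into strongly damped modes, at an a priori unbounded cost. Sections 5 and 6 show that it recovers quickly. Section 7 completes the proof of Theorem 2, and Section 8 proves Theorem 3.

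## 2. Standard facts

Put $X_T=C([0,T];H^2)$. We always take $\varepsilon$ small after fixing $M$. "With high probability" means with probability tending to one as $\varepsilon\to0$, uniformly in the data under consideration.

**(F1)** We have $\|B(u,v)\|_{m-1}\le C\|u\|_2\|v\|_m$ for $|m|\le2$. By Duhamel's formula, for any path $u\in X_T$ the propagator $\Phi^u(t,s)$ is bounded on $H^m$ for $-3\le m\le2$. Within this range it gains one derivative at the cost $C(t-s)^{-1/2}$. Its Dyson series shows that it is entire in $u$.

By duality, for $\eta\in H^3$ the adjoint solution $\Phi^u(T,t)^*\eta$ is bounded and Lipschitz in $u$ with values in $H^3$. It is Lipschitz in $t$ with values in $H^1$. All constants are uniform on bounded sets.

**(F2)** Replace the noise in (1) by a path in $C([0,T];H^3)$ vanishing at $0$. The solution in $X_T$ is a $C^1$ function of this path and of $u(0)\in H^2$, and is Lipschitz on bounded sets. For $T>0$, the value $u(T)\in H^2$ depends continuously on the path and on $u(0)\in H^0$.

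**(F3)** Put $h=M^2\varepsilon^2\le1$ and $I=\int_0^1\|u\|_2^2dt$. There are $c,C$, independent of $M$, such that for $0<\kappa\le c/h$,
$$\mathbb E\exp\big[\kappa\big(\|u(1)\|_1^2+I/12\big)\big]\le\exp\big[\kappa\big(\tfrac12\|u(0)\|_1^2+C\big)\big].$$
This is the usual exponential supermartingale bound for $e^{t-1}\|u(t)\|_1^2$. Iterating it gives $\mathbb Ee^{\kappa\|u\|_1^2}\le e^{C\kappa}$ for the stationary solution.

**(F4)** Give a deterministic control $g=g_1+g_2$, with $g_2$ valued in $E$, the *cost* $\int(\|g_1\|_\gamma^2+M^{-2}\|g_2\|^2)dt$. Suppose an event has probability at least $1/2$ when $g$ is added to the force. By Cameron–Martin and Cauchy–Schwarz, it has probability at least $\frac14\exp(-\mathrm{cost}/\varepsilon^2)$ without $g$.

In Sections 3–7 we fix a Hopf shear flow, and a function $0\le\beta\in C_c^\infty(0,1)$ with $\int\beta=1$.

## 3. Coordinates near the Hopf point

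Write $u=u_*+z+w$, where $z\in E$ and
$$dz=-Az\,dt+M\varepsilon\,dW',\qquad dw=\big(Lw+\tfrac12B(w,w)+B(z,w)+f-f_*\big)dt+\varepsilon\,dW.\tag{3}$$
Let $\mathcal L$ be the generator of $(z,w)$. This process has a stationary law by Krylov–Bogoliubov, and under it $u$ is stationary. We write $|z|=\|z\|$. The constants in this section do not depend on $M$.

For real $v$, put $v_c=\ell(v)\varphi+\overline{\ell(v)\varphi}$ and $\Pi v=v-v_c$. The semigroup $e^{tL}$ decays exponentially on the range of $\Pi$. On that range,
$$\|y\|_*^2=\|y\|_2^2+K_0\int_0^\infty\|e^{tL}y\|^2dt$$
defines a Hilbert norm equivalent to $\|\cdot\|_2$. For $K_0$ large,
$$2\langle Ly,y\rangle_*\le-\|y\|_3^2,\qquad|\langle R,y\rangle_*|\le C\|R\|_1\|y\|_3.\tag{4}$$

Define
$$\zeta=\ell(w),\qquad\chi(\zeta)=\zeta^2\chi_2+\overline{\zeta^2\chi_2}+|\zeta|^2\chi_0,\qquad y=\Pi w-\chi(\zeta),$$
$$m=|\zeta|^2+\|y\|_2,\qquad D=|z|+\|w\|_2.$$
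Comparing fibres gives
$$\begin{gathered}\ell B(w_c,w_c)=0,\qquad\ell B(z,w_c)=0,\qquad\ell B(w_c,\chi(\zeta))=\Gamma|\zeta|^2\zeta,\\ \chi'(\zeta)(i\omega\zeta)=L\chi(\zeta)+\tfrac12B(w_c,w_c),\end{gathered}\tag{5}$$
where $\chi'$ is the real derivative. The second identity uses $N\ge4$. It says that the strong noise has no first-order effect on the critical eigenvalue.

For $\|w\|_2\le1$ and all $z$, Itô's formula and (5) give
$$\begin{aligned}d\zeta&=\big(i\omega\zeta+\Gamma|\zeta|^2\zeta+\ell B(y,w_c)+R_1\big)dt+\varepsilon\,d\ell(W),\\ dy&=(Ly+R_2)\,dt+\varepsilon\big(\Pi\,dW-\chi'(\zeta)\,d\ell(W)\big),\end{aligned}\tag{6}$$
with
$$|R_1|\le C(m^2+|z|m+\varepsilon^2),\qquad\|R_2\|_1\le C\big(\|w\|_2(m+|z|)+\varepsilon^2\big).$$

**Lemma 4.** *There are $K_1,r_0>0$ and $C_0\ge1$ with the following property. For $\|w\|_2\le r_0$ and all $z$, the function $V=|\zeta|^2+K_1\|y\|_*^2$ is comparable to $\|w\|_2^2$, and*
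$$\mathcal LV\le-cm^2+C_0|z|^2V+C_0\varepsilon^2,\qquad d[V]\le C_0\varepsilon^2V\,dt.$$

*Proof.* By (4) and (6), the leading terms of $\mathcal LV$ are at most
$$-2a|\zeta|^4+C|\zeta|^2\|y\|_2-\tfrac12K_1\|y\|_3^2.$$
This is at most $-2cm^2$ for $K_1$ large. The remaining terms are at most $2|\zeta||R_1|+C\|R_2\|_1^2+C\varepsilon^2$. For small $r_0$, Young's inequality bounds them by $cm^2+C|z|^2\|w\|_2^2+C\varepsilon^2$. The other assertions are immediate. ∎

Since $m\ge cV$, it follows that
$$\mathcal LV\le-cm^2+C(|z|^4+\varepsilon^2)\le-\varepsilon V+C(|z|^4+\varepsilon^2).\tag{7}$$

For a solution $v$ of the linearised equation, put $\xi=\ell(v)$ and $\varrho=\|\Pi v\|_*/|\xi|$. We have $\dot v=Lv+B(z+w,v)$. For small $D$, (4) therefore gives
$$\tfrac d{dt}\varrho^2\le-c\varrho^2+CD^2+CD(1+\varrho)\varrho^2.\tag{8}$$

Fix a small $r\in(0,r_0)$, depending only on $u_*$, and let $\tau=\inf\{t\ge0:D\ge r\}$. By (8), the cone $\mathcal C=\{\varrho\le1\}$ is forward invariant until time $\tau$.

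## 4. The stationary measure selects the Hopf point

We first use shear controls to steer every state to $u_*$. The following lemma is an instance of the RAGE approach to inviscid damping [LX].

**Lemma 5.** *There is $\mathbf u=(U(x_2),0)\in E$ such that $S=B(\mathbf u,\cdot)$ satisfies $\liminf_{t\to\infty}\|e^{tS}w\|=0$ for every $w\in H^1$ with zero $x_1$-average.*

*Proof.* Take $U=\sin x_2-\delta\sin3x_2$ with $\delta>0$ small. Then $K=-U''/U$ is smooth and positive, and
$$K^{-1}=1+8\delta(1+2\cos2x_2)+O(\delta^2).$$
In terms of the vorticity $\Omega=\Delta\psi$, the equation $\dot w=Sw$ is $\dot\Omega+U\partial_1(\Omega+K\psi)=0$. It conserves
$$\mathcal Q=\int\big(K^{-1}|\Omega|^2-|\nabla\psi|^2\big).$$

Restrict to $k_1\ne0$. Write $\Omega=\Omega'+\Omega''$, where $\Omega'$ contains the modes $(\pm1,0)$. Then
$$\mathcal Q\ge(8\delta-C\delta^2)\|\Omega'\|^2-C\delta\|\Omega'\|\|\Omega''\|+(\tfrac12-C\delta)\|\Omega''\|^2.$$
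So $e^{tS}$ is unitary for a norm equivalent to $\|\cdot\|_1$. The embedding $H^1\subset H^0$ is compact. By the RAGE theorem, it suffices to exclude eigenvalues.

An eigenfunction $\psi(x_2)e^{ijx_1}$, with $j\ne0$ and $\psi\in H^2(\mathbb T)$, satisfies
$$(U-c)(\psi''-j^2\psi)=U''\psi$$
for some real $c$. If $c=0$, then $\Omega=-K\psi$, so $\mathcal Q=0$ and $\psi=0$.

If $c\ne0$, then $U''\neq0$ wherever $U=c$, so $\psi$ vanishes at those points. Away from them,
$$\operatorname{Re}\Big(\bar\psi\psi'-\frac{U'|\psi|^2}{U-c}\Big)'=\Big|\psi'-\frac{U'\psi}{U-c}\Big|^2+j^2|\psi|^2.$$
Integrate between consecutive zeros of $U-c$, or over the circle if there are none. The boundary terms vanish because $\psi\in C^1$ and $U$ is analytic. Hence $\psi=0$. ∎

**Lemma 6.** *Let $\mathcal B=\{|z|+\|w\|_1\le R\}$. Consider (3) with $\varepsilon=0$, $f=f_*$, and an $E$-valued control $g$ in the $z$-equation. There is $C_*=C_*(R)$ with the following property. For every neighbourhood of $0$ in $E\times H^2$ there is a time $T$ at which every state in $\mathcal B$ can be steered into that neighbourhood, with $\int\|g\|^2\le C_*$.*

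*Proof.* By (7), all uncontrolled orbits starting in some open neighbourhood $\mathcal O$ of $0$ converge to $0$ uniformly. The set $\mathcal B$ is compact in $E\times H^0$. By (F2) and a finite covering, it suffices to steer each individual state into $\mathcal O$.

First steer $z$ to $0$ in unit time. The resulting $w=w^0$ is smooth. Next impose $z(t)=nt_0\beta(nt)\mathbf u$ for a time $1/n$. In the variable $s=nt$,
$$\partial_sw=t_0\beta(s)Sw+n^{-1}\big(Lw+\tfrac12B(w,w)\big).$$
Compare this in $L^2$ with the smooth solution of the equation without the last term. The energy estimate shows that the final value tends to $e^{t_0S}w^0$ in $H^0$ as $n\to\infty$.

The operator $S$ annihilates shear flows. By Lemma 5, we can therefore bring $w$ arbitrarily close in $H^0$ to the $x_1$-average of $w^0$, with $z=0$. The uncontrolled orbit of that shear flow solves the heat equation, so it enters $\mathcal O$. By (F2), so do nearby orbits. ∎

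We now compare the cost of reaching $u_*$ with the cost of leaving it, in the spirit of [FW].

**Proposition 7.** *For each sufficiently large $M$ there is $c_1\in(0,1)$ such that, for small $\varepsilon$, the stationary process satisfies*
$$\mathbb P(\tau\le1)\le e^{-c_1/\varepsilon^2},\qquad\mathbb E\big[(m^2+|z|^2+D^4)\mathbf 1_{D<r}\big]\le C\varepsilon^2.\tag{9}$$

*Proof.* Recall that $h=M^2\varepsilon^2$. By (F3) and the Gaussian tails of $z$, there is $R$, independent of $M$, with $\mathbb P((z,w)\notin\mathcal B)\le e^{-1/h}$. Put $K=C_*(R)+4$ and
$$J=\tfrac12|z|^2+\frac1{4C_0}\log(1+V/\delta).$$
Given $r'\in(0,r)$, choose $\delta\in(0,1)$ so small that $J\le K$ implies $\|w\|_2<r'$.

The noises driving $z$ and $w$ are independent. Hence, on $\{J\le K\}$, Lemma 4 gives
$$he^{-J/h}\mathcal Le^{J/h}\le-\tfrac14|z|^2-\frac{cV^2}{\delta+V}+\frac C{M^2\delta}+\frac{Ch}\delta.$$
If $J\ge1$, then $|z|\ge1$ or $V\ge\delta$. The right side is then negative, once $M$ is large and $\varepsilon$ is small. If $J<1$, it is at most $1$. Thus $\mathcal Le^{J/h}\le e^{2/h}$ on $\{J\le K\}$.

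Let $\Theta=e^{\min(J,K)/h}$. Stopping when $J$ reaches $K$ shows that, from every initial state,
$$\mathbb E\Theta(T)\le\Theta(0)+Te^{2/h}.$$
Take $T$ from Lemma 6 for the neighbourhood $\{J<1/2\}$. By (F2) and (F4), from every state in $\mathcal B$ we have $\mathbb P(J(T)<1)\ge\frac14e^{-C_*/h}$. Stationarity now yields
$$0=\mathbb E[\Theta(T)-\Theta(0)]\le Te^{2/h}-\tfrac14e^{-C_*/h}\big(e^{K/h}-e^{1/h}\big)\,\mathbb P\big(J\ge K,\ (z,w)\in\mathcal B\big).$$
Hence $\mathbb P(\|w\|_2\ge r')\le2e^{-1/h}$ for small $\varepsilon$. For $r'$ small, the first bound in (9) follows from (F2) and the Gaussian tails of $z$ and of the noise.

For the second bound, integrate (7) up to $\tau\wedge1$. The stationary expectation of $V\mathbf 1_{D<r}$ is constant in time, so the boundary terms cancel up to $C\mathbb P(\tau\le1)$. Thus
$$\mathbb E[m^2\mathbf 1_{D<r}]\le C\big(\varepsilon^2+\mathbb E|z|^4+\mathbb P(\tau\le1)\big).$$
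Finally, $z$ is Gaussian with variance $O(\varepsilon^2)$, and $D^4\le C(m^2+|z|^2)$ for $D<r$. ∎

From now on $M$ is fixed as in Proposition 7, and constants may depend on it.

## 5. Tangent vectors stay at low frequency

As in [HPRY], we use high frequencies of the noise to transfer part of the tangent vector to low frequencies. Our implementation uses a single Gaussian coordinate.

For $\eta\in H^3$ define $T_\eta v=\mathsf P\big((\nabla\eta+\nabla\eta^{\mathsf T})v\big)$. Then
$$\langle\eta,B(q,v)\rangle=\langle T_\eta v,q\rangle,\qquad\|T_\eta v\|\le C\|\eta\|_{5/2}\|v\|,\qquad\|T_\eta v\|_1\le C\|\eta\|_3\|v\|_1.$$
Call a finite family $(\eta_j)$ *coercive* if, for some $c>0$,
$$\max_j\big(|\langle\eta_j,v\rangle|+\|T_{\eta_j}v\|\big)\ge c\|v\|\qquad\text{for all }v\in H^0.$$
This property is stable under small perturbations in $H^{5/2}$.

A coercive family exists. For $\eta=\nabla^\perp e^{ip\cdot x}$, the operator $T_\eta$ shifts the frequency $k$ to $k+p$. The weight has modulus $2|p\cdot k||p\times k|/|k|^2+o(1)$ as $|k|\to\infty$. For $p=(1,0)$ and $p=(1,1)$, these limiting weights have no common zero. So it suffices to take the real and imaginary parts of these two fields, together with finitely many low Fourier modes.

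Write $\Lambda(v)=\|v\|_1/\|v\|$, and let $P_K$ be the projection onto the frequencies $|k|\le K$.

**Lemma 8.** *Given $T,R,c_0>0$, there are $\delta,C>0$ with the following property. Suppose that $\|\bar u\|_{X_T}\le R$, $\|\eta\|_3\le R$, $\|v\|=1$ and $K\ge\Lambda(v)/\delta$. Put*
$$F(u)=\langle\eta,\Phi^u(T,0)v\rangle,\qquad\bar\eta=\Phi^{\bar u}(T,0)^*\eta,$$
*and assume $\|T_{\bar\eta}v\|\ge c_0$. Then there is $p_0=P_Kp_0$, with $\|p_0\|=1$ and $\|p_0\|_1\le C\Lambda(v)$, such that the pulse $p(t)=K^2\beta(K^2t)p_0$ satisfies*
$$F'(u)p\ge c_0/2\qquad\text{whenever }\|u-\bar u\|_{X_T}\le\delta.$$
*For such $u$ and every $q\in X_T$, we also have $|F'(u)q|\le C\int_0^T\|q\|dt$.*

*Proof.* Put $v(t)=\Phi^u(t,0)v$ and $\eta(t)=\Phi^u(T,t)^*\eta$. Then
$$F'(u)q=\int_0^T\langle T_{\eta(t)}v(t),q(t)\rangle\,dt,$$
which gives the last assertion.

Let $p_0$ be $P_KT_{\bar\eta}v$, normalised. The discarded part of $T_{\bar\eta}v$ has norm at most $C\Lambda(v)/K\le C\delta$. For $t\le K^{-2}$, Duhamel's formula, (F1) and interpolation give
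$$\|v(t)-v\|\le Ct^{1/2}\Lambda(v)\le C\delta,\qquad\|\eta(t)-\bar\eta\|_{5/2}\le C(t^{1/4}+\delta).$$
Hence $F'(u)p\ge c_0-C\delta^{1/2}$. ∎

**Proposition 9.** *There is $\kappa>0$ such that $\mathcal V=\Lambda(v)^4e^{\kappa\|u\|_1^2}$ satisfies, for small $\varepsilon$ and all initial data,*
$$\mathbb E\mathcal V(1)\le\tfrac12\mathcal V(0)+C\log^2\varepsilon,\qquad\sup_{t\le1}\mathbb E\Lambda(t)^4\le C\mathcal V(0).$$

*Proof.* Normalise $\|v\|=1$ at the time considered. The log-convexity identity of [BT] reads
$$\tfrac12\tfrac d{dt}\Lambda^2=-\|(A-\Lambda^2)v\|^2+\langle B(u,v),(A-\Lambda^2)v\rangle.$$
Together with $|\langle B(u,v),v\rangle|\le C\|u\|_1\|v\|\|v\|_1$, it gives
$$\tfrac d{dt}\Lambda^2\le C\|u\|_2^2\Lambda^2,\qquad\big|\tfrac d{dt}\log\|v\|+\Lambda^2\big|\le\tfrac12\Lambda^2+C\|u\|_1^2.\tag{10}$$
In particular $\Lambda(t)\le e^{CI}\Lambda(0)$ for $t\le1$.

Fix $\kappa$ large. Then (F3) gives the second assertion. With Cauchy–Schwarz it also gives, for any event $\mathcal E$,
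$$\mathbb E[\mathcal V(1)\mathbf 1_{\mathcal E}]\le\mathbb P(\mathcal E)^{1/2}\Lambda(0)^4\exp\big[\kappa\big(\tfrac12\|u(0)\|_1^2+C\big)\big].\tag{11}$$
This proves the first assertion when $\|u(0)\|_1$ exceeds a large constant $R_1$.

For $\|u(0)\|_1\le R_1$, we claim that
$$\Lambda(1)^2\le C\log(\Lambda(0)/\varepsilon)\quad\text{with high probability.}\tag{12}$$
Given this, apply (11) to the exceptional event and (F3) to its complement. This gives $\mathbb E\mathcal V(1)\le o(1)\mathcal V(0)+C\log^2(\Lambda(0)/\varepsilon)$, which suffices.

To prove (12), note that with high probability $I\le C$, $\|u(1/2)\|_2\le R$ and $\Lambda(1/2)\le C\Lambda(0)$, for suitable constants. By (10), for $T\le1/2$,
$$\Lambda(1)^2\le\frac{e^{CI}}T\Big(2\log\frac{\|v(1/2)\|}{\|v(1/2+T)\|}+CI\Big).$$
Restart at time $1/2$. It remains to find $T=T(R)\le1/2$ such that, if $\|u(0)\|_2\le R$, $\|v(0)\|=1$ and $K=\Lambda(0)/\varepsilon$, then
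$$\|v(T)\|\ge cK^{-\gamma-5}\quad\text{with high probability.}\tag{13}$$

Let $\bar u$ be the noiseless solution and $(\eta_j)$ a coercive family. For small $T$, the family $\Phi^{\bar u}(T,0)^*\eta_j$ is uniformly coercive. Thus, for some $\eta=\eta_j$, either $|F(\bar u)|\ge c_0$ or Lemma 8 applies. In the first case (13) follows from (F1) and (F2).

In the second case, take the pulse $p$ and put
$$g=\dot p+Ap-P_KB(u(0),p).$$
Its Cameron–Martin norm $|g|=(\int\|g\|_\gamma^2dt)^{1/2}$ is at most $CK^{\gamma+3}$. The derivative of $u$ with respect to the noise path, in the direction $\int_0^\cdot g$, is $p+q$, where $q(0)=0$ and
$$\dot q=-Aq+B(u,q)+B(u-u(0),p)+(1-P_K)B(u(0),p).$$
Estimate the last two terms in $L^1_tH^{-1}$ and use (F1):
$$\int_0^T\|q\|\,dt\le C\sup_{t\le K^{-2}}\|u(t)-u(0)\|_{L^\infty}+C\Lambda(0)/K.$$

Let $\mathcal E_0$ be the event that $\varepsilon(W+MW')$ has norm at most $\delta'$ in $C([0,T];H^3)$. It has high probability. On it, $u$ is bounded in $H^2$ and $\|u(t)-u(0)\|\le Ct+\delta'$. By interpolation, the last display is small when $\delta'$ and $\varepsilon$ are small. Fix $\delta'$ so that $F'(u)(p+q)\ge c_0/4$ on $\mathcal E_0$.

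Write $W=X|g|^{-1}\int_0^\cdot g+W^\perp$, where $X$ is a standard Gaussian independent of $W^\perp$. Condition on $W^\perp$ and $W'$. By convexity, $\mathcal E_0$ corresponds to an interval of values of $X$. On this interval,
$$\partial_XF\ge\frac{c_0\varepsilon}{4|g|}\ge cK^{-\gamma-4}.$$
Therefore $\mathbb P(\mathcal E_0\cap\{|F|\le K^{-\gamma-5}\})\le C/K\le C\varepsilon$. This proves (13). ∎

## 6. Tangent vectors return to the cone

Let $\mathcal P$ be the space of paths $q\in C_c^\infty((0,1);H^2)$ involving finitely many frequencies. For $q\in\mathcal P$, the path $u_*+q$ solves the noiseless equation with force $f_*$ and control $\dot q-Lq-\frac12B(q,q)$. By the *cost of $q$* we mean the cost of this control in (F4), taking $g_2=0$. We identify $\operatorname{Re}\ell$ and $\operatorname{Im}\ell$ with smooth fields.

**Lemma 10.** *For every $\theta>0$ there is a coercive family consisting of fields $\Phi^{u_*+q}(1,0)^*\eta$, where $\eta\in\{\operatorname{Re}\ell,\operatorname{Im}\ell\}$ and $q\in\mathcal P$ has cost at most $\theta$.*

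*Proof.* It suffices to show that these fields span a dense subspace of $H^3$, since finite combinations of them then approximate a coercive family.

Let $v\in H^{-3}$ annihilate them. By analyticity, $\ell(\Phi^{u_*+q}(1,0)v)=0$ for all $q\in\mathcal P$. Take $q=\sum t_i\beta_i(t)q_i$, with disjoint ordered bumps $\beta_i$ of integral one. Differentiate once in each $t_i$ at $0$, and let the bumps concentrate at time $1/2$. Since $\ell e^{L/2}=e^{i\omega/2}\ell$, we find that $e^{L/2}v$ belongs to
$$\mathcal N=\big\{v'\in C^\infty:\ \ell\big(B(q_n,\cdot)\cdots B(q_1,\cdot)v'\big)=0\text{ for all }n\ge0\text{ and all trigonometric polynomials }q_i\big\}.$$
Here we allow complex fields. An analytic semigroup is injective, so it suffices to show that $\mathcal N=\{0\}$. As in [BPS], we use diagonal operators to do this.

On stream functions $e_k=e^{ik\cdot x}$, the operator $B_p=B(e_p,\cdot)$ acts by
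$$B_pe_k=\frac{(p\times k)(|k|^2-|p|^2)}{|k+p|^2}\,e_{k+p},\tag{14}$$
with value $0$ if $k+p=0$. As $j\to\infty$, the operators $j^{-3}B_{-jp}B_{jp}$ converge pointwise on $C^\infty$ to the Fourier multiplier $2(p\times k)^2(p\cdot k)/|k|^2$. The space $\mathcal N$ is closed in $C^\infty$ and invariant under every $B_p$. It is therefore invariant under the multipliers
$$k_1^2k_2/|k|^2\qquad\text{and}\qquad k_1k_2^2/|k|^2.$$

On the fibre of $\ell$, the coordinate $k_1\ne0$ is constant, so these two multipliers are bounded and separate points. Write $\ell(v')=\sum\ell_kv'_k$. By Stone–Weierstrass, $\ell_kv'_k=0$ for every $k$ and every $v'\in\mathcal N$. Thus all elements of $\mathcal N$ vanish at some fixed frequency $k^\circ$.

Given $k\ne0$, choose $k'$ parallel to neither $k$ nor $k^\circ$, with $|k'-k|\ne|k|$ and $|k^\circ-k'|\ne|k'|$. By (14), $B_{k^\circ-k'}B_{k'-k}$ moves the coefficient at $k$ to $k^\circ$ with a nonzero factor. Hence $\mathcal N=\{0\}$. ∎

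Let $(z,w)$ now be stationary. Let $v(0)$ be an independent centred Gaussian in $H^2$ with full support. By Proposition 9,
$$\sup_t\mathbb E\Lambda(t)^4\le C\log^2\varepsilon.\tag{15}$$

**Proposition 11.** *For small $\varepsilon$, $\ \limsup_{t\to\infty}\mathbb P(v(t)\notin\mathcal C)\le e^{-c/\varepsilon^2}$.*

*Proof.* Put $\theta=c_1/6$ and $t_\varepsilon=\lceil\varepsilon^{-3}\rceil$. We first show that, from any deterministic state with $D<r$ and $\Lambda\le e^{1/\varepsilon^2}$,
$$\mathbb P\big(\tau\le2t_\varepsilon\text{ or }v(2t_\varepsilon)\in\mathcal C\big)\ge e^{-3\theta/\varepsilon^2}.\tag{16}$$
There are three steps, and we restart the clock after each.

*Step 1: relaxation.* By (7), $\mathbb E[D(t_\varepsilon)^2\mathbf 1_{\tau>t_\varepsilon}]\le C\varepsilon$. By Proposition 9, $\mathbb E\Lambda(t_\varepsilon)^4\le C\log^2\varepsilon$. So with high probability either $\tau\le t_\varepsilon$, or at time $t_\varepsilon$ we have $D\le\varepsilon^{1/4}$ and $\Lambda\le|\log\varepsilon|$.

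*Step 2: creating a critical component.* Start from such a state, with $\|v\|=1$. Lemma 10 gives $\eta$, and $q$ from a fixed finite list of paths of cost at most $\theta$, such that either $|F(u_*+q)|\ge c_0$ or Lemma 8 applies with $\bar u=u_*+q$ and $T=1$.

In the second case take $K=\varepsilon^{-\delta_1}$, with $\delta_1>0$ small depending only on $\gamma$. The norms of $p$ and $\dot p$ that enter the cost are bounded by fixed powers of $K$. So, for $0\le\nu\le\varepsilon^{1/8}$, the path $\nu p$ is $o(1)$ in $X_1$, and $q+\nu p$ has cost at most $2\theta$. By Lemma 8, $|F(\bar u+\nu p)|\ge c\varepsilon^{1/8}$ at one endpoint of this interval.

In either case we have $q^\sharp\in\mathcal P$, of cost at most $2\theta$, with
$$|\ell(\Phi^{u_*+q^\sharp}(1,0)v)|\ge c\varepsilon^{1/8}.$$
Add the corresponding control to the $w$-equation. With high probability, $\|u-u_*-q^\sharp\|_{X_1}\le C\varepsilon^{1/4}$, and hence
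$$D(1)\le C\varepsilon^{1/4},\qquad\varrho(1)\le C\varepsilon^{-1/8}.$$
By (F4), these two bounds hold without the control with probability at least $\frac14e^{-2\theta/\varepsilon^2}$.

*Step 3: alignment.* Start from such a state. By (7), the maximal inequality for supermartingales and the Gaussian tails of $z$, with high probability $D\le\varepsilon^{1/6}$ for a time $\log^2\varepsilon$. Then $D(1+\varrho)$ starts and remains small in (8). So $\varrho$ decreases exponentially until $v$ enters $\mathcal C$, where it stays until $\tau$. This proves (16).

Let $b(t)=\mathbb P(v(t)\notin\mathcal C)$. Cone invariance, the Markov property, (9), (15) and (16) give
$$b(t+2t_\varepsilon)\le\big(1-e^{-3\theta/\varepsilon^2}\big)b(t)+2t_\varepsilon e^{-c_1/\varepsilon^2}+Ce^{-4/\varepsilon^2}\log^2\varepsilon.$$
Since $3\theta=c_1/2$, iteration finishes the proof. ∎

## 7. Proof of Theorem 2

**Reduction to one time block.** The time-one propagators are compact, and their $\log^+$ norms are integrable by (10). By Ruelle's multiplicative ergodic theorem [Ru], almost surely every vector outside a proper closed subspace grows at rate $\lambda_1$. Our Gaussian $v(0)$ almost surely avoids this subspace. By (10) and (15), $\frac d{dt}\log\|v\|$ has $L^2(\mathbb P)$ norm at most $C|\log\varepsilon|$. Hence
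$$\lambda_1=\lim_{t\to\infty}t^{-1}\mathbb E\log\|v(t)\|.\tag{17}$$

Fix $T$, and divide time into blocks of length $T/\varepsilon$. Call a block *good* if $D<r$ throughout it and $v\in\mathcal C$ at its start. By Propositions 7 and 11, every sufficiently late block is good with probability at least $1-e^{-c/\varepsilon^2}$. By Cauchy–Schwarz, the bad event contributes $o(1)$ to the expected increment of $\log\|v\|$ over the block.

In the cone, $\|v\|$ is comparable to $|\xi|$. So it suffices to study the increment of $\log|\xi|$ on the good event, at the price of an error bounded independently of $T$ and $\varepsilon$. Shift time so that the block starts at $0$. We work on $\{v(0)\in\mathcal C\}$ and before time $\tau$; the expectations below include the indicators of these events.

**The tangent equation.** Put $Y=(\Pi v-\chi'(\zeta)\xi)/|\xi|$. Differentiating the identities (5) and using Itô's formula gives
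$$\begin{aligned}\dot\xi&=i\omega\xi+\Gamma(2|\zeta|^2\xi+\zeta^2\bar\xi)+\ell B(y,v_c)+R_3,\\ dY&=(LY+R_4)\,dt-\varepsilon\chi'(d\ell(W))\,\xi/|\xi|,\end{aligned}$$
where
$$|R_3|\le CD(m+|z|+\|Y\|_2)|\xi|,\qquad\|R_4\|_1\le C(m+|z|+D\|Y\|_2+\varepsilon^2).$$
These two constants depend only on $u_*$. Since $r$ is small, the term $D\|Y\|_2$ is absorbed by (4). Using (9), we get
$$\mathbb E\|Y(t)\|_2^2\le C(e^{-ct}+\varepsilon^2).$$

Two consequences follow. First,
$$\mathbb E\int_0^{T/\varepsilon}|R_3|/|\xi|\,dt=O(\varepsilon^{1/2}).$$
Second, $|\frac d{dt}\log|\xi||\le C(m+|z|+\|Y\|_2)$. So the increment of $\log|\xi|$ over the block is bounded in $L^2(\mathbb P)$, uniformly in $\varepsilon$.

**The limit.** In the slow time $s=\varepsilon t$, put
$$Z=\varepsilon^{-1/2}e^{-i\omega t}\zeta,\qquad\Xi=e^{-i\omega t}\xi/|\xi(0)|,$$
$$a_1=\varepsilon^{-1}\ell B(y,\varphi),\qquad a_2=\varepsilon^{-1}e^{-2i\omega t}\ell B(y,\bar\varphi).$$
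By (6), (9) and the estimate on $R_3$,
$$\begin{aligned}dZ&=(\Gamma|Z|^2Z+a_1Z+a_2\bar Z+r_1)\,ds+\sigma\,d\mathsf B,\\ \partial_s\Xi&=\Gamma(2|Z|^2\Xi+Z^2\bar\Xi)+a_1\Xi+a_2\bar\Xi+r_2\Xi,\end{aligned}\tag{18}$$
where $r_1,r_2\to0$ in $L^1(0,T)$ in probability. By (9), the functions $a_1,a_2$ are bounded in $L^2(0,T)$ in probability.

They also average to zero. For $\varpi\in\{0,2\omega\}$, integrate the equation for $e^{-i\varpi t}y$ and apply $(L-i\varpi)^{-1}$ on the range of $\Pi$. For each fixed $s$, this gives
$$\Big\|\int_0^{s/\varepsilon}e^{-i\varpi t}y\,dt\Big\|=O(\varepsilon^{1/2})\quad\text{in probability}.$$
Indeed, the boundary terms are $O(\varepsilon)$, we have $\mathbb E\|R_2\|_1=O(\varepsilon^{3/2})$, and the martingale is $O(\varepsilon^{1/2})$. Thus $a_1,a_2\to0$ weakly in $L^2(0,T)$, in probability.

By (9), $\mathbb E|Z(s)|^4\le C$, with $C$ independent of $T$. Along any sequence $\varepsilon\to0$, with any admissible forces and any sufficiently late blocks, we may pass to a subsequence on which $(Z(0),\Xi(0))$ converges in law.

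Then $(Z,\Xi)$ converges in law, uniformly on $[0,T]$, to a solution of (2) and its linearisation. This follows from pathwise continuity of (18). If the data and driving paths converge, $r_j\to0$ in $L^1$, and $a_j\rightharpoonup0$ in $L^2$, then the solutions are equicontinuous until they leave a large ball. Every limit solves the limiting equations, whose solution is unique and global.

By the $L^2(\mathbb P)$ bound above, the expected increment of $\log|\xi|$ converges to $\mathbb E\log|\Xi(T)|$ for the limiting process. That process satisfies $\sup_{s\le T}\mathbb E|Z(s)|^4\le C$.

**Large $T$.** Uniformly over limiting processes with this moment bound,
$$T^{-1}\mathbb E\log|\Xi(T)|\longrightarrow\sigma\sqrt a\,\lambda_H(b/a)\qquad(T\to\infty).$$
Indeed, the left side is the integral of a continuous function of $(Z,\Xi/|\Xi|)$, bounded by $C|Z|^2$, against the time-averaged law. These laws are tight, and their limit points are stationary. By (B) and the ergodic theorem, the integral against any stationary law is $\sigma\sqrt a\,\lambda_H(b/a)$.

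Summing over blocks in (17), letting $\varepsilon\to0$, and then letting $T\to\infty$ proves Theorem 2. ∎

## 8. Proof of Theorem 3

We perturb the Kolmogorov flow at its long-wave threshold [MS]; see [CDMV] for rigorous long-wave expansions about general shear flows. One perturbation makes the first unstable wave oblique, an effect found by Dubrulle and Frisch [DF]. A second makes it dispersive. Notation in this section is local.

Rescale space by $N$. The basic stream function becomes
$$\Psi=R\cos x_2+P\cos2x_2+Q\sin2x_2=\sum\Psi_ne^{inx_2},$$
and frequencies lie in $N^{-1}\mathbb Z^2$. This rescaling preserves (H1), (H2) and $b/a$. We work with stream functions, using (14).

A fibre is now $k+\mathbb Ze$, with $k=(\alpha,\beta)$ and $|\beta|\le1/2$. We allow all real $k$, and omit the zero frequency. Let $\psi_n$ be the coefficient at $k+ne$, and put $\kappa_n=|k+ne|^2$.

### 8.1. Stability at the threshold

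**Lemma 12.** *For $\Psi=\sqrt2\cos x_2$, no fibre contains an eigenvalue with $\operatorname{Re}\lambda\ge0$.*

*Proof.* If $\alpha=0$, then $L=\Delta$. By symmetry assume $\alpha>0$ and $0\le\beta\le1/2$. Put $\nu=\alpha/\sqrt2$ and $d_n=(\kappa_n-1)\psi_n$. The eigenvalue equation is
$$(\lambda+\kappa_n)\kappa_n\psi_n=\nu(d_{n+1}-d_{n-1}).\tag{19}$$
Suppose $\operatorname{Re}\lambda\ge0$. It suffices to show that $d\equiv0$. We have
$$D_n:=(\operatorname{Re}\lambda+\kappa_n)\kappa_n(\kappa_n-1)|\psi_n|^2=\nu\operatorname{Re}(d_{n+1}\bar d_n-d_n\bar d_{n-1}),$$
so $\sum D_n=0$. Only $D_0$ and $D_{-1}$ can be negative, and $\kappa_0\le\kappa:=\kappa_{-1}$. We may therefore assume $\kappa_0<1$.

Summing over a tail $n\ge m$ on which $\kappa_n\ge1$ gives
$$0\le\sum_{n\ge m}D_n=-\nu\operatorname{Re}(d_m\bar d_{m-1}),\qquad|d_m|\le\nu\frac{\kappa_m-1}{\kappa_m^2}|d_{m-1}|\le\frac\nu4|d_{m-1}|.\tag{20}$$
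Left tails satisfy the analogous bounds. We shall prove
$$|D_0|\le\kappa_0^2|d_0|^2.\tag{21}$$
Since $|D_0|\ge\kappa_0^2|d_0|^2/(1-\kappa_0)$, this forces $d_0=0$.

*Case $\kappa\ge1$.* Here (21) follows from (20), because $\nu^2(\kappa_1+\kappa-2)=\alpha^2\kappa_0\le\kappa_0^2$. Then (20) gives $d\equiv0$.

*Case $\kappa<1$.* Put $x=1-\kappa=2\beta-\kappa_0$ and $Y=\lambda+\kappa$. Note that $\kappa\ge\alpha^2+1/4$, so $\alpha^2\le\kappa^2$ and $x\le3/4$. Let $S_+=\sum_{n\ge1}D_n$ and $S_-=\sum_{n\le-2}D_n$.

By (20), and by (19) at $n=-1$,
$$S_-\le\tfrac x8|D_{-1}|,\qquad\nu|d_0|\le|Y|(\kappa+x/8)|\psi_{-1}|.$$
Since $(1-x/8)(1-x)\ge(1-7x/8)^2$, it follows that
$$|D_{-1}|-S_-\ge x\nu^2|d_0|^2\operatorname{Re}(1/Y).$$

By (20) we can write $-\nu d_2=td_1$, with $\operatorname{Re}t\ge0$ and $|t|\le\alpha^2/8$. Put $Z=\kappa_1(\lambda+\kappa_1)+(\kappa_1-1)t$. Then (19) at $n=1$ gives
$$S_+=(2\kappa_0+x)\nu^2|d_0|^2\operatorname{Re}(1/Z).$$
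We have $|Z|\ge1$ and $\kappa_1-1<4\beta$. Hence
$$\operatorname{Re}\frac1Z\le\operatorname{Re}\frac1{\kappa_1(\lambda+\kappa_1)}+\frac{\beta\alpha^2}2\le\operatorname{Re}\frac1{\lambda+1}+\frac{\beta\alpha^2}2.$$
Also $-\operatorname{Re}(\lambda+s)^{-2}\le1/(8s^2)$ for $s>0$, so
$$\operatorname{Re}\frac1{\lambda+1}-\operatorname{Re}\frac1Y\le\frac x{8\kappa}\le\frac\beta{1+4\alpha^2}.$$
Adding these bounds gives $\operatorname{Re}(1/Z-1/Y)\le\beta$. Consequently
$$|D_0|=S_+-(|D_{-1}|-S_-)\le\nu^2(2\kappa_0+2\beta^2)|d_0|^2\le\kappa_0^2|d_0|^2.$$
So $d_0=0$. Then $S_+=0$ and $|D_{-1}|=S_-\le|D_{-1}|/8$, which gives $d\equiv0$. ∎

### 8.2. Long waves

Let $k=\rho(\cos\vartheta,\sin\vartheta)$ with $\rho$ small. Write $\psi_0=X/(i\rho)$. We call $X$ the *slow* coordinate and the $\psi_n$, $n\ne0$, the *fast* coordinates. All sums below are over nonzero indices. By (14),
$$\begin{aligned}(L\psi)_X&=-\rho^2X+i\cos\vartheta\sum_nn\Psi_{-n}(\rho^2+2n\beta)\psi_n,\\ (L\psi)_n&=-\kappa_n\psi_n-i\cos\vartheta\,\frac{n(n^2-\rho^2)}{\kappa_n}\Psi_nX-\frac\alpha{\kappa_n}\sum_{m+l=n}m\Psi_m(\kappa_l-m^2)\psi_l.\end{aligned}\tag{22}$$

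In every polynomially weighted $\ell^2$ space, this is an analytic family with compact resolvent, including at $\rho=0$. At $\rho=0$ it has a simple eigenvalue $0$, and the other eigenvalues are $-n^2$. So for small $\rho$ there is one simple eigenvalue $\mu$ near $0$, analytic in all parameters. The remaining spectrum lies in $\{\operatorname{Re}\lambda<-1/2\}$.

Normalise the eigenvector by $X=1$. At $\rho=0$ it has $\psi_n=-i\cos\vartheta\,\Psi_n/n$. Since $\sum n|\Psi_n|^2=0$, the first row of (22) gives $\mu=\rho^2G(\rho,\vartheta)$ with $G$ analytic. The second row then gives
$$\partial_\rho\psi_n\big|_{\rho=0}=\frac{4i\cos\vartheta\sin\vartheta}{n^2}\Psi_n+\frac{i\cos^2\vartheta}{n^3}\sum_{m+l=n}\frac{m(l-m)}l\Psi_m\Psi_l.$$
Insert this in the first row. Only $(m,l)=\pm(1,-2),\pm(-2,1)$ contribute to the cubic sums, and we obtain
$$\begin{aligned}G(0,\vartheta)&=-1+\tfrac12(R^2+P^2+Q^2)\cos^2\vartheta\,(1-8\sin^2\vartheta)-\tfrac94R^2P\cos^3\vartheta\sin\vartheta,\\ \partial_\rho G(0,0)&=\tfrac98iR^2Q.\end{aligned}\tag{23}$$

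At the base point $(R,P,Q)=(\sqrt2,0,0)$, with $\vartheta=0$, we have $\mu=O(\rho^3)$ and $\psi_{\pm2}=O(\rho^2)$. Thus $\psi_{\pm1}=\mp i(1-3\rho^2)/\sqrt2+O(\rho^3)$. So at the base point,
$$G(\rho,0)=-3\rho^2+O(\rho^3),\qquad G(0,\vartheta)=-\sin^2\vartheta\,(1+8\cos^2\vartheta).\tag{24}$$

Complex conjugation gives $G(-\rho,\vartheta)=\overline{G(\rho,\vartheta)}$. If $Q=0$, the symmetry $x\mapsto-x$ shows that $G$ is real.

### 8.3. Choice of parameters and (H1)

Fix $S\in\mathbb R$, and let the integer $J$ tend to infinity. Set
$$N=J^4,\qquad k_*=(J,1)/N=h(\cos\vartheta_*,\sin\vartheta_*),\qquad\beta_*=1/N,\qquad Q=Sh.$$
Then $h\sim J^{-3}$, $\vartheta_*\to0$ and $h^2=o(\beta_*)$.

Choose $(R,P)\to(\sqrt2,0)$ so that
$$\operatorname{Re}G(h,\vartheta_*)=0,\qquad\partial_\vartheta G(0,\vartheta_*)=0.$$
The implicit function theorem permits this. By (23), the Jacobian in $(R,P)$ at the base point is $\operatorname{diag}(\sqrt2,-9/2)$.

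The real part of $G$ is even in $\rho$, and the imaginary part vanishes when $\rho=0$ or $Q=0$. Therefore (23) and (24) give
$$\begin{aligned}\operatorname{Re}G&=(3+o(1))h^2-(3+o(1))\rho^2-(9+o(1))(\vartheta-\vartheta_*)^2,\\ \operatorname{Im}G&=(\tfrac94+o(1))Sh\rho,\end{aligned}\tag{25}$$
where $o(1)\to0$ as $(\rho,\vartheta,1/J)\to0$.

By conjugation it suffices to consider $\alpha\ge0$. Fix a small neighbourhood of $(\rho,\vartheta)=(0,0)$. For large $J$, all fibres outside it are stable:

- for small $\rho$, by (24);
- for $k$ in a compact set away from $0$, by Lemma 12 and continuity of the spectrum;
- for large $\alpha$, by the energy estimate;
- for $k=0$, because $L=\Delta$ there.

Inside the neighbourhood, suppose first that $k\in N^{-1}\mathbb Z^2$ is not parallel to $k_*$. Then $|k\times k_*|\ge N^{-2}$, so
$$\rho|\vartheta-\vartheta_*|\ge N^{-2}/h\sim J^{-5}\gg h^2.$$
By (25), $\operatorname{Re}G<0$. Otherwise $k=jk_*$ for a positive integer $j$, and (25) gives $\operatorname{Re}G<0$ for $j\ge2$. This proves (H1).

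Write $\mu_j$ for the eigenvalue $\mu$ at $jk_*$. Then (25) also gives
$$2\mu_1-\mu_2=h^4\big(36-\tfrac{27}2iS+o(1)\big).\tag{26}$$

### 8.4. The cubic coefficient

For $j\in\{-1,1,2\}$, let $\varphi_j$ and $\ell_j$ be the right and left eigenvectors at $jk_*$. We use $\rho=jh$ and $\vartheta=\vartheta_*$, and normalise by $X=1$ and $\ell_j(\varphi_j)=1$. Then $\varphi_{-1}=\bar\varphi_1$.

By (22), the slow coordinate of $\ell_j$ is $1+o(1)$, and the fast coordinates are
$$(\varphi_j)_n=-i\Psi_n/n+o(1),\qquad(\ell_j)_n=2ij\beta_*\Psi_{-n}+o(\beta_*).$$
Here and below, estimates on vectors hold in every polynomially weighted norm.

Let $\psi,\psi'$ lie in the fibres $jk_*,lk_*$, with $j+l\in\{1,2\}$. By (14), the slow coordinate of $B(\psi,\psi')$ is
$$-i\cos\vartheta_*\sum_nn\big[(l^2-j^2)h^2-2n(j+l)\beta_*\big]\psi_n\psi'_{-n}.\tag{27}$$
The fast coordinates of $B(\psi,\psi')$ are bounded when the coordinates of $\psi$ and $\psi'$ are bounded. This also holds when $j+l=0$, where there is no slow coordinate. Thus $\chi_0=O(1)$, and $\ell_{j+l}B(\psi,\psi')=O(\beta_*)$ for bounded inputs.

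For $\psi=\varphi_j$ and $\psi'=\varphi_l$, the expression (27) is $2i(j+l)\beta_*(1+o(1))$, because $\sum|\Psi_n|^2\to1$. The two slow–fast interactions give fast coordinates $-2\Psi_n+o(1)$. These contribute $-4i(j+l)\beta_*(1+o(1))$ to the pairing with $\ell_{j+l}$. Hence
$$\ell_{j+l}B(\varphi_j,\varphi_l)=-2i(j+l)\beta_*(1+o(1)).$$

The resolvent $(2\mu_1-L)^{-1}$ on the fibre $2k_*$ is uniformly bounded on $\ker\ell_2$. Therefore
$$\chi_2=\frac{-2i\beta_*(1+o(1))}{2\mu_1-\mu_2}\,\varphi_2+O(1).$$
Using (26), we conclude that
$$\Gamma=\frac{-4\beta_*^2(1+o(1))}{2\mu_1-\mu_2}+O(\beta_*)=-\frac{4\beta_*^2}{h^4}\Big(\frac1{36-\frac{27}2iS}+o(1)\Big).$$
So $a>0$ for large $J$, and $b/a\to-3S/8$. Since $S$ was arbitrary, Theorem 3 follows, and with it Theorem 1. ∎
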